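# A finitely generated simple torsion group measure equivalent to a free group

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct finitely generated infinite simple torsion groups that are measure equivalent to the free group $F_2$. Hence a non-amenable treeable group need not contain $F_2$, and acylindrical hyperbolicity is not a measure equivalence invariant. The latter answers a question of Osin. More generally, we show that every group obtained from a finitely generated non-abelian free group by successively killing suitable high powers has an invariant random spanning tree in its Cayley graph.

## 1. Introduction

A countable group is *treeable* if it has an essentially free probability measure preserving action whose orbits can be given, measurably, the structure of trees. By theorems of Gaboriau [Ga1] and Hjorth [Hj], a group is measure equivalent to $F_2$ if and only if it is treeable with cost in $(1,\infty)$; see the introduction of [CGMT]. We settle two questions.

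1. Must a non-amenable treeable group contain $F_2$? This is the von Neumann–Day problem for treeable groups.
2. Is acylindrical hyperbolicity a measure equivalence invariant? This is Question 2.20(b) in Osin's ICM survey [Os3].

**Previous results.** The basic treeable groups are free products of amenable groups and lattices in $\mathrm{SL}_2(\mathbb R)$ or in automorphism groups of trees. Gaboriau [Ga3] and Alonso [Al] obtained more by amalgamating along measure free factors. Bridson, Tweedale and Wilton [BTW] treated elementarily free groups. Conley, Gaboriau, Marks and Tucker-Drob [CGMT] proved strong treeability for elementarily free groups and for groups with planar Cayley graphs. To my knowledge, every non-amenable group previously known to be treeable contains $F_2$.

A non-amenable treeable group has positive first $\ell^2$-Betti number. This necessary condition was achieved for torsion groups by Osin [Os1], for residually finite torsion groups by Lück and Osin [LO], and for finitely generated simple groups by Osin and Thom [OT]. These results do not give treeability. In the opposite direction, Donoso-Echenique and Silva [DS] recently showed that free Burnside groups of large odd exponent are not treeable.

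**New results.** Both questions have negative answers.

**Theorem A.** *Let $n\ge2$ and $0<\varepsilon<1/2$. There are continuum many non-isomorphic $n$-generated infinite simple torsion groups that are treeable and have cost greater than $n-\varepsilon$. There is also a residually finite $n$-generated torsion group that is treeable with cost greater than $n-\varepsilon$. All these groups are measure equivalent to $F_2$.*

A torsion group neither contains $F_2$ nor is acylindrically hyperbolic. The groups in Theorem A inherit the measure equivalence invariants of $F_2$. For example, they are non-amenable and have the Haagerup property (see [Fu]).

Theorem A follows from a general result. For an infinite order element $w$ of a hyperbolic group, let $E(w)$ be the maximal virtually cyclic subgroup containing $w$. Let $G_0$ be free on a set $S$ of size $n\ge2$. Consider a finite or infinite sequence
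$$G_k=G_{k-1}/\langle\!\langle w_k^{q_k}\rangle\!\rangle ,$$
where $w_k\in G_{k-1}$ has infinite order and $\langle w_k^{q_k}\rangle$ is normal in $E_k=E(w_k)$. Normality holds for all multiples of some positive integer, and for every exponent if $E_k$ is cyclic. Put $\bar E_k=E_k/\langle w_k^{q_k}\rangle$, and let $G$ be the direct limit.

**Theorem B.** *Suppose each $q_k$ exceeds a threshold depending only on $w_k$ and the previous steps. Then every $G_k$ is non-elementary hyperbolic, and the Cayley graph of $(G,S)$ has a $G$-invariant random spanning tree. The group $G$ is treeable, and*
$$\operatorname{cost}(G)=1+\beta_1^{(2)}(G)=n-\sum_k\frac1{|\bar E_k|}.$$

In particular, for every $1\ne w\in F_n$, the group $F_n/\langle\!\langle w^q\rangle\!\rangle$ is measure equivalent to $F_2$ for all large $q$.

**Method.** Matsuda, Oguni and Yamagata [MOY] construct hyperbolically embedded virtually free subgroups in two steps. They first combine subgroups along high powers to get an undistorted free subgroup. They then shrink it, so that it has finite intersection with all conjugates of prescribed subgroups.

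A torsion group has no such subgroups, and we work with *invariant random subtrees*, which we call walls. Section 4 shows that they are undistorted, which resembles their first step. Section 6 shrinks the walls, in the spirit of their second step, so that they have bounded overlap with all later relators.

Markov chains on the walls then give random ranks to the edges of the Cayley graph. Deleting an edge of top rank from each relator cycle leaves a spanning tree. This last step extends the use of one-ended forests in planar duals in [BLPS, Ga3, CGMT].

## 2. Small cancellation

Let $\Gamma_k$ and $\Gamma=\Gamma_\infty$ be the Cayley graphs of $G_k$ and $G$, with edge sets $G_k\times S$ and $G\times S$. The maps $\Gamma_0\to\Gamma_1\to\dots\to\Gamma$ are coverings. When measuring distances, we identify an edge with its midpoint. If the sequence is finite, level indices range only over its terms.

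An *axis of level $k$* is a coset $Y=gE_k\subset\Gamma_{k-1}$. Let $\pi_Y$ be nearest point projection, and put
$$d_Y(x,y)=\operatorname{diam}\big(\pi_Y(x)\cup\pi_Y(y)\big),\qquad \|x,y\|_k=\sup_Y d_Y(x,y).$$
These functions satisfy the triangle inequality. For points of $\Gamma_i$ with $i<k$, we compute $\|x,y\|_k$ on their images in $\Gamma_{k-1}$.

We use standard hyperbolic geometry [BH]. In this section $K$ denotes various constants that depend on $G_{k-1}$ and $w_k$ but not on $q_k$.

- Axes are quasiconvex and quasi-isometric to lines, and $d_Y(x,y)\le d(x,y)+K$.
- The projection of an axis to a different axis has diameter at most $K$.
- If $d_Y(x,y)>K$, every geodesic $[x,y]$ has a subsegment of length at least $d_Y(x,y)-K$ within distance $K$ of $Y$. Conversely, a subsegment in a fixed neighbourhood of $Y$ has length at most $d_Y(x,y)$ plus a constant.
- A geodesic from $x$ to a point near $Y$ passes near $\pi_Y(x)$.

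Choose a vertex $o$ minimizing $Q_k=d(o,w_k^{q_k}o)$. Note that $Q_k\to\infty$ as $q_k\to\infty$. Let $\ell_k$ be the concatenation of the $\langle w_k^{q_k}\rangle$-translates of a geodesic $[o,w_k^{q_k}o]$. By minimality, its subpaths of length $Q_k$ between vertices are geodesic. So for large $q_k$ it is a quasigeodesic with constants independent of $q_k$, at Hausdorff distance at most $K$ from $E_k$.

The translates $h\ell_k$ with $h\in Y$ are the *lines* of $Y=gE_k$. By normality, $gw_k^{q_k}g^{-1}$ translates each of them along itself by $Q_k$.

**Theorem 2.1** (Olshanskii). *For large $q_k$, the group $G_k$ is non-elementary hyperbolic. Moreover, if distinct points $y,y'\in\Gamma_{k-1}$ have the same image in $\Gamma_k$, then $\|y,y'\|_k\ge0.9Q_k$.*

For the first assertion see [Ol] or [Os3, §4.2]. The second is the Greendlinger lemma [Ol, Lemma 6.6], [Os2, Lemma 4.4], in the following way. Take as relators the cyclic shifts of the label of $[o,w_k^{q_k}o]$ and their inverses. These are geodesic words. Lines that fellow travel for a long time belong to the same axis, so they determine the same conjugate of $\langle w_k^{q_k}\rangle$. Hence, for any fixed $\epsilon,\mu,\rho>0$, the condition $C(\epsilon,\mu,\rho)$ holds for large $q_k$. The cited lemma gives a subsegment of $[y,y']$ whose ends are $\epsilon$-close to the ends of an arc of a line, of length between $(1-23\mu)Q_k$ and $Q_k$. Take $\mu$ small.

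We always take $q_k$ large enough that
$$\|x,y\|_k\le d(x,y)+Q_k/100. \tag{1}$$

**Lemma 2.2.** *The following hold when the exponents are large.*

(a) *Let $x,y,y'\in\Gamma_i$, and suppose $y,y'$ have the same image in $\Gamma_j$, where $i\le j\le\infty$. If $\|x,y\|_l+\|x,y'\|_l<0.9Q_l$ for every level $l$ with $i<l\le j$, then $y=y'$.*

(b) *If the distance between $x,y\in\Gamma_{k-1}$ is preserved in $\Gamma_k$, then $\|x,y\|_k\le0.51Q_k$.*

(c) *If $x,y\in\Gamma_{k-1}$ and $\|x,y\|_k\le0.38Q_k$, then every geodesic between their images in $\Gamma_k$ lifts to a geodesic from $x$ to $y$.*

*Proof.* (a) We may assume $j$ is finite. Apply Theorem 2.1 successively at levels $j,j-1,\dots,i+1$.

(b) Otherwise $[x,y]$ passes within $K$ of two points $a,b$, in this order, that are $0.505Q_k$ apart along a line. A conjugate $g$ of $w_k^{\pm q_k}$ satisfies $d(a,gb)\le0.495Q_k$. Then
$$d(x,gy)\le d(x,y)-0.01Q_k+4K<d(x,y),$$
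a contradiction.

(c) Lift the geodesic starting at $x$, and let $y'$ be its endpoint. By (b), $\|x,y'\|_k\le0.51Q_k$. By (a), $y'=y$. ∎

## 3. Cells, nodes and walls

### Cells

We require $Q_k\ge20Q_{k-1}$, where $Q_0=1$. By (1) and Lemma 2.2(a), the image $\bar\ell_k$ of $\ell_k$ in $\Gamma$ is a simple cycle of length $Q_k$. Every element of $\bar E_k$ has a representative of length at most $Q_k/2+K$, so $\bar E_k$ embeds in $G$ for the same reason.

A *cell of level $k$* is a coset $D=g\bar E_k$ in $G$. A *framing* chooses an element $h_D\in D$ for every cell. It defines the boundary cycle $\partial D=h_D\bar\ell_k$.

A framing pulls back to the covers. For $j\ge k$, each coset of $\bar E_k$ in $G_j$ gets a boundary cycle in $\Gamma_j$, which maps isomorphically to the one below. In $\Gamma_{k-1}$, each axis $Y$ gets a line $\ell_Y$, which covers the boundary of the corresponding cell. In particular, the number of level $k$ cells whose boundary contains a given edge is bounded independently of $q_k$ and of the framing.

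**Lemma 3.1.** *For any framing, attaching discs along all the cycles $\partial D$ makes $\Gamma$ simply connected.*

*Proof.* The graph $\Gamma_0$ is a tree. Suppose $\Gamma_{k-1}$ with the discs of levels less than $k$ is simply connected. The group $N=\ker(G_{k-1}\to G_k)$ acts freely on this complex. So $\Gamma_k$ with those discs has fundamental group $N$. The level $k$ discs kill all conjugates of $w_k^{q_k}$, and these generate $N$. This completes the induction. Finally, every loop in $\Gamma$ lifts to a loop in some $\Gamma_k$. ∎

### Nodes and walls

A *node of level $k$* is a set of edges of $\partial D$, where $D$ is a specified cell of level $k$. Given a collection of nodes, let $\Phi_k$ be the bipartite incidence graph between the edges of $\Gamma$ and the nodes of level at most $k$. Its components are the *$k$-walls*. Thus a $0$-wall is a single edge.

A *chain of length $m$* is a non-backtracking path $e_0,\nu_1,e_1,\dots,\nu_m,e_m$ in $\Phi_k$, where the $e_a$ are edges of $\Gamma$ and the $\nu_a$ are nodes.

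For $j\ge k$, pulling the nodes back to $\Gamma_j$ gives a covering graph of $\Phi_k$. We use it to speak of $k$-walls and chains in $\Gamma_j$.

Constants $B_k,L_k,Z_k$ are chosen below. For $0\le i<j$, consider the condition

**(T$_{i,j}$)** $\ \|e,e'\|_j\le B_j$ whenever $e,e'$ lie in the same $i$-wall in $\Gamma_i$.

A *system of height $k$* is a framing together with nodes of levels $1,\dots,k$, subject to the following requirements. For each $1\le i\le k$, condition (T$_{i-1,i}$) holds, and every cell $D$ of level $i$ satisfies:

- **(N1)** The nodes on $D$ are disjoint. Their union contains exactly one edge from each $(i-1)$-wall that meets $\partial D$.
- **(N2)** Distinct edges of a node are at distance between $L_i$ and $0.35Q_i$ along $\partial D$.
- **(N3)** Each node has at least $Z_i$ edges. It contains three edges that are pairwise at least $0.3Q_i$ apart along $\partial D$.

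The system is *transverse* if (T$_{i,j}$) holds for all $i\le k$ and **all** $j>i$.

### Order of the constants

Suppose the first $k-1$ steps and $w_k$ are given. We make the following choices in order.

1. By the Morse lemma, choose $\rho_k$ such that for every $s$ there is a number $B(s)$ with the following property. Suppose $e_0,\dots,e_m\in\Gamma_{k-1}$ satisfy
$$|a-b|\le d(e_a,e_b)\le Q_{k-1}|a-b|\quad\text{for all }a,b,$$
and $d_Y(e_0,e_m)>B(s)$ for a level $k$ axis $Y$. Then $s+1$ consecutive terms lie within $\rho_k$ of $Y$.

2. Choose $\kappa_k$ such that at most $\kappa_k$ level $k$ axes pass within $\rho_k$ of any point, and the $\rho_k$-neighbourhood of an axis has at most $\kappa_kR$ edges in any ball of radius $R\ge1$.

3. Choose an integer $t_k\ge2$ such that, with $s_k=t_k^{\,k}$,
$$\kappa_k^3\,Q_{k-1}^3\,s_k^2\,(3/4)^{t_k}\le3^{-k}. \tag{2}$$
Put $B_k=B(s_k)$.

4. Choose the integers $L_k$ and $M_k$ supplied by Proposition 4.1 and Lemma 5.2. They depend only on $G_{k-1}$, $w_k$ and $B_k$.

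5. Choose $0<p_k\le1$ such that $p_k$ times the number of level $k$ cells through any edge is at most $2^{-k}$. Choose integers $b_k,Z_k$ with
$$2^{b_k}\ge16M_k,\qquad Z_k\ge 2^{b_k+1}\,p_k^{-1}\prod_{1\le i<k}(8Q_i)^{M_k}. \tag{3}$$

6. Finally, take $q_k$ large compared with all these constants. In particular we require $q_k>2^{k+1}$ and
$$Q_k\ge10B_k,\qquad Q_k\ge20s_kQ_{k-1}. \tag{4}$$

Every later use of "$q_k$ is large" refers to the last choice. None of the constants depends on the framing or the nodes.

## 4. Combination: walls are undistorted trees

**Proposition 4.1.** *If $L_k$ and then $q_k$ are large enough, the following hold for every system of height $k$ and every chain $e_0,\nu_1,\dots,\nu_m,e_m$ in $\Gamma_k$.*

(a) *$m\le d(e_0,e_m)\le Q_km$. In particular, the $k$-walls in $\Gamma_k$ are trees.*

(b) *If $\nu_a$ has level $k$, then every geodesic from $e_0$ to $e_m$ passes within $Q_k/100$ of both $e_{a-1}$ and $e_a$.*

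*Proof.* We use induction on $k$. The case $k=0$ and the upper bound in (a) are clear. In this proof, the constants $K$ may also depend on $B_k$, but not on $L_k$ or $q_k$.

Lift the chain to $\Gamma_{k-1}$, replacing each passage through a level $k$ node by the shorter arc of the corresponding cycle. These arcs lift to geodesics $[x_a,y_a]\subset\ell_{Y_a}$, for $1\le a\le t$, with lengths in $[L_k,0.35Q_k]$. Call the ends of the lifted chain $y_0$ and $x_{t+1}$. Each pair $y_a,x_{a+1}$ is joined by a chain in a $(k-1)$-wall, so
$$\|y_a,x_{a+1}\|_k\le B_k. \tag{5}$$
If $t=0$, the result follows from induction and Lemma 2.2(c). Assume $t\ge1$.

*Consecutive axes differ.* Suppose $Y_a=Y_{a+1}$. By (N1), $y_a$ and $x_{a+1}$ have the same image in $\Gamma$. So their distance along $\ell_{Y_a}$ is a multiple of $Q_k$. By (5), they coincide when $q_k$ is large. The chain between them is then trivial by induction, and the two nodes coincide by (N1). This contradicts non-backtracking.

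*The lifted chain follows a geodesic.* Let $z_a$ be the midpoint of $[x_a,y_a]$, and put $z_0=y_0$ and $z_{t+1}=x_{t+1}$. By (5) and the bound on projections between distinct axes, both $x_{a+1}$ and $z_{a+1}$ project to $Y_a$ within $K$ of $y_a$. Similarly, $y_{a-1}$ and $z_{a-1}$ project within $K$ of $x_a$.

Consequently $[z_a,z_{a+1}]$ passes within $K$ of $y_a$ and then of $x_{a+1}$. Since $[x_a,y_a]$ is geodesic, the Gromov products $(z_{a-1}\mid z_{a+1})_{z_a}$ are at most $K$ once $L_k$ is large. Also $d(z_a,z_{a+1})\ge L_k/2-K$.

By the local-to-global principle, for large $L_k$ every geodesic $\gamma$ from $y_0$ to $x_{t+1}$ passes within $K$ of the $z_a$ in order. It therefore decomposes as
$$\gamma=J_0I_1J_1\cdots I_tJ_t,$$
where the ends of $I_a$ are within $K$ of $x_a$ and $y_a$. By induction,
$$|\gamma|\ge\sum_{a=0}^t d(y_a,x_{a+1})+t(L_k-K)\ge(m-t)+t=m.$$

*The geodesic survives in $\Gamma_k$.* Let $P$ be a subsegment of $\gamma$ lying within $K$ of an axis $Y$. By (5), each $P\cap J_a$ has length at most $K$. The same holds for $P\cap I_a$ unless $Y_a=Y$. So for large $L_k$, the segment $P$ contains no entire $I_a$ with $Y_a\ne Y$.

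Since consecutive axes differ, $P$ meets at most three of the $I_a$, and at most one with $Y_a=Y$. Hence
$$\|y_0,x_{t+1}\|_k\le0.35Q_k+K\le0.38Q_k.$$
By Lemma 2.2(c), every geodesic from $e_0$ to $e_m$ lifts to such a $\gamma$. Both assertions follow. ∎

## 5. How a wall meets a cell

**Lemma 5.1.** *In a transverse system of height $k$, each $i$-wall in $\Gamma_i$, for $i\le k$, maps isomorphically onto an $i$-wall in $\Gamma$. In particular, the walls in $\Gamma$ are trees.*

*Proof.* The map is a covering. By transversality and Lemma 2.2(a), distinct edges of $\Gamma_i$ in the wall have distinct images. ∎

Call a set $A$ of edges *$k$-avoidable* if the following holds for every node $\nu$ of level $i\le k$: if $W$ is the $i$-wall containing $\nu$, then some component of $W\setminus\{\nu\}$ contains no edge of $A$. This property passes to subsets.

**Lemma 5.2.** *There is $M_k$, depending only on $G_{k-1}$, $w_k$ and $B_k$, with the following property. In a transverse system of height $k-1$, let $V$ be a $(k-1)$-wall and $D$ a cell of level $k$. Then $A=V\cap\partial D$ lies in an arc of at most $M_k$ edges, and $A$ is $(k-1)$-avoidable.*

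*Proof.* Suppose $e,e'\in A$ lie in the same $i$-wall, where $i\le k-1$. Join them by the chain in that wall, and also by a shortest arc $\alpha$ of $\partial D$. Lift both to $\Gamma_i$ from the same edge $x$, and let $y$ and $y'$ be the respective endpoints. We claim that
$$y=y'. \tag{6}$$

Transversality gives $\|x,y\|_l\le0.1Q_l$ for all $l>i$. The lift of $\alpha$ to $\Gamma_{k-1}$ is geodesic, and hence so are its lifts to the earlier graphs. By Lemma 2.2(b), $\|x,y'\|_l\le0.51Q_l$ for $i<l<k$. The same bound holds for $l\ge k$ by (1), since $|\alpha|\le Q_k/2$. Lemma 2.2(a) now proves (6).

Take $i=k-1$. The lift of $\alpha$ is a geodesic on a line $\ell_Y$, and its ends satisfy $d_Y(x,y)\le B_k$. So $|\alpha|\le B_k+K$. For large $q_k$, it follows that $A$ lies in an arc $\beta$ of at most $M_k$ edges, with $M_k$ as stated and $M_k<Q_k/2$.

Now let $\nu$ be a node of level $i<k$, and let $W$ be its $i$-wall. Take edges $u_1,u_2,u_3\in\nu$ as in (N3). Suppose each of the three corresponding components of $W\setminus\{\nu\}$ contains an edge of $A$.

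Lift $W$ to $\Gamma_i$. By (6), the lifts of these three edges of $A$ lie on a single lift of $\beta$, which is a geodesic. By Proposition 4.1(b), this geodesic passes within $Q_i/100$ of the lifts of $u_1,u_2,u_3$. By (N2), (N3) and Lemma 2.2(c), those lifts have pairwise distances in $[0.3Q_i,0.35Q_i]$. We obtain three points on a geodesic with all pairwise distances in $[0.28Q_i,0.37Q_i]$, which is impossible. ∎

## 6. Shrinking: an invariant random transverse system

We remove long periodic chains using the Lovász local lemma, in the spirit of nonrepetitive colourings [AGHR].

**Proposition 6.1.** *There is a $G$-invariant random framing and collection of nodes that is almost surely a transverse system at every height.*

*Proof.* Choose the elements $h_D$ independently and uniformly. This gives a transverse system of height $0$.

For $1\le i<j$, call a chain in an $i$-wall in $\Gamma_i$ *$(i,j)$-bad* if:

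- it has length at most $s_j$ and passes through exactly $t_j$ nodes of level $i$;
- its image in $\Gamma_{j-1}$ lies within $\rho_j$ of a level $j$ axis;
- any two of its edges satisfy $\|e,e'\|_l\le B_l$ for $i<l<j$.

Suppose we have an invariant random transverse system of height $k-1$ with no $(i,j)$-bad chains for $i<k$. We extend it to height $k$ with the same properties.

**Step 1: provisional nodes.** Let $D$ be a level $k$ cell. Select one edge of $\partial D$ from each $(k-1)$-wall meeting it. By Lemma 5.2, every arc of $2M_k$ edges contains a selected edge.

Divide $\partial D$ into $90$ equal arcs. Within each arc, colour the selected edges in order, cyclically, with $L_k$ colours. For each $1\le a\le30$ and each colour, form a node from the edges of that colour in arcs $a$, $a+30$ and $a+60$.

For large $q_k$, these nodes satisfy (N1) and (N2). Each consists of three *parts*, each part has at least $2Z_k$ edges, and edges in different parts are at least $0.3Q_k$ apart.

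So families of nodes with these properties exist on $D$. Choose one uniformly, together with its division into parts, independently for each $D$. This gives an invariant random *provisional* system of height $k$.

**Step 2: counting bad chains.** Fix $j>k$ and a provisional level $k$ node $\nu$ in $\Gamma_k$. We count the $(k,j)$-bad chains through $\nu$.

There are at most $Q_{j-1}$ choices for an edge $e\in\nu$ on the chain, and then at most $\kappa_j$ choices for the axis. There are at most $\kappa_jQ_{j-1}s_j$ choices for the image in $\Gamma_{j-1}$ of each end of the chain. By the third condition of badness and Lemma 2.2(a), applied with $x=e$, each end is determined by its image. The ends determine the chain, because walls in $\Gamma_k$ are trees. So there are at most
$$\kappa_j^3\,Q_{j-1}^3\,s_j^2 \tag{7}$$
such chains. Badness is invariant under deck transformations, so (7) also bounds the number of images of such chains through a node in $\Gamma$.

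Distinct level $k$ nodes $\nu_a,\nu_b$ of a bad chain have distinct images in $\Gamma$. Indeed, suppose $\nu_b=g\nu_a$ for a deck transformation $g$. By badness, (1) and (4), both $\|e_a,e_b\|_l$ and $\|e_a,g^{-1}e_b\|_l$ are at most $Q_l/10$ for all $l>k$. Lemma 2.2(a) gives $g^{-1}e_b=e_b$, so $g=1$.

**Step 3: splitting.** Split each provisional level $k$ node into two nodes as follows. Colour each of its three parts red and blue, as evenly as possible, uniformly at random and independently. The red edges form one new node and the blue edges the other.

Every outcome satisfies (N1)–(N3). Two given distinct edges of a provisional node receive the same colour with probability at most $1/2$.

A bad chain of the provisional system *survives* if, at each of its level $k$ nodes, its entering and leaving edges have the same colour. Every $(k,j)$-bad chain of the split system comes from a surviving one.

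For the image in $\Gamma$ of a $(k,j)$-bad chain, let $\mathcal A$ be the event of survival, and call $j$ its type. It depends on the colourings of $t_j$ nodes, and under independent colourings $\mathbb P(\mathcal A)\le2^{-t_j}$. Put $x_{\mathcal A}=(3/4)^{t_j}$. By (2) and (7), the sum of the $x_{\mathcal A}$ over all events involving a given node is at most $1/3$. Writing $\mathcal A'\sim\mathcal A$ when two events share a node, we get
$$x_{\mathcal A}\prod_{\mathcal A'\sim\mathcal A}(1-x_{\mathcal A'})\ge(3/4)^{t_j}(2/3)^{t_j}\ge\mathbb P(\mathcal A).$$

This is the hypothesis of the Moser–Tardos theorem [MT]. Its conclusion is that, if one repeatedly resamples the variables of events that currently occur, then $\mathcal A$ is resampled at most $x_{\mathcal A}/(1-x_{\mathcal A})$ times in expectation.

We resample in rounds, to preserve invariance. Assign a type to each round so that every type recurs infinitely often. In a round of type $j$, give independent uniform labels to the occurring events of type $j$. Resample each one whose label is smaller than those of all its labelled neighbours.

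Events resampled together have disjoint sets of variables, and each resampling has only finitely many predecessors through shared variables. So the witness trees of [MT] are finite, and their bound applies unchanged. It shows that each node is recoloured only finitely often, almost surely.

No event occurs in the limit. Otherwise it would occur in all late rounds. It has finitely many neighbours of its own type, so it would almost surely be resampled infinitely often.

The procedure is measurable and equivariant. It yields an invariant random system of height $k$ with no bad chains.

**Step 4: transversality.** We prove (T$_{k,j}$) by induction on $j>k$. By the earlier cases and Lemma 2.2(c), distances along a chain in $\Gamma_k$ are preserved in $\Gamma_{j-1}$. If (T$_{k,j}$) fails, Proposition 4.1(a) and the choice of $B_j$ give a chain of length $t_j^{\,k}\le s_j$ whose image lies within $\rho_j$ of a level $j$ axis.

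Divide this chain into $t_j$ equal blocks. If every block contains a level $k$ node, some subchain contains exactly $t_j$ such nodes. Otherwise one block lies in a $(k-1)$-wall, and we repeat the argument inside that block.

A $0$-wall has no chain of positive length. So for some $1\le i\le k$ we obtain a subchain in an $i$-wall with exactly $t_j$ nodes of level $i$. Its lift to $\Gamma_i$ is $(i,j)$-bad, because (T$_{i,l}$) is already known for $i<l<j$. This is a contradiction. ∎

## 7. Ranks

**Proposition 7.1.** *There is a $G$-invariant random pair, consisting of a framing and a function $r$ from the edges of $\Gamma$ to $\{1,2,\dots\}$, such that no edge maximizes $r$ on the boundaries of two different cells.*

Fix a realization of the system from Proposition 6.1. The *state* of an edge $e$ consists of a rank $r(e)$ and a label $\lambda(e)$. The label is either blank or a cell whose boundary contains $e$.

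In the *base law*, rank and label are independent, $\mathbb P(r(e)=m)=2^{-m}$, and each level $j$ cell through $e$ is the label with probability $p_j$. The choice of $p_j$ makes this possible. Put
$$c_k(M)=\prod_{1\le i\le k}(8Q_i)^{-M}.$$

**Lemma 7.2.** *One can assign to each $k$-wall $W$, measurably and equivariantly, a law $P_W$ for the states of its edges such that:*

(a) *For $k=0$ it is the base law. For $k\ge1$ its marginal on each $(k-1)$-wall $V\subset W$ is $P_V$.*

(b) *Let $\nu$ be a level $k$ node of $W$ on a cell $D$. Almost surely, the set $\bigcup_V(V\cap\partial D)$, where $V$ ranges over the $(k-1)$-walls meeting $\nu$, has a unique edge of maximal rank, and this edge has label $D$.*

(c) *Let $A\subset W$ be $k$-avoidable with $|A|\le M$. Let $e\in A$, let $D$ be a level $j$ cell through $e$, and suppose $2^m\ge16M$. Then*
$$P_W\big(r(e)=m,\ \lambda(e)=D,\ r<m\text{ on }A\setminus\{e\}\big)\ge c_k(M)\,p_j\,2^{-m}.$$

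*Proof.* The case $k=0$ is clear. Let $k\ge1$. Contract each $(k-1)$-wall in $W$ to a point. By Lemma 5.1, this gives a bipartite tree $\mathcal T$ whose vertices are $(k-1)$-walls and level $k$ nodes.

**Variables.** A wall $V$ carries the states $\sigma_V$ of its edges, with law $P_V$. Write $b=b_k$. A node $\nu$ carries a pair $(R_\nu,I_\nu)$ of independent variables. Here $\mathbb P(R_\nu=m)=2^{b-m}$ for $m>b$, and $I_\nu$ is uniform on the $|\nu|$ walls adjacent to $\nu$. The wall $I_\nu$ will supply the top edge in (b), with rank $R_\nu$.

**Coupling a node to an adjacent wall.** Let $\nu$ lie on the cell $D$, and let $V$ meet $\nu$ in the edge $u$. Let $h$ be the maximal rank on $V\cap\partial D$. Let $\mathcal E_m$ be the event that $r(u)=m$, that $\lambda(u)=D$, and that all other edges of $V\cap\partial D$ have smaller rank. These events are disjoint. By Lemma 5.2 and induction,
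$$P_V(h=m)\le M_k2^{-m}\quad(m\ge1),\qquad P_V(\mathcal E_m)\ge c_{k-1}(M_k)\,p_k\,2^{-m}\quad(m>b).$$
Define
$$\mu=\frac1{|\nu|}\sum_{m>b}2^{b-m}\,P_V(\,\cdot\mid\mathcal E_m).$$
This measure has mass $1/|\nu|$. Since $|\nu|\ge Z_k$, (3) gives $\mu\le P_V/2$. Hence
$$P'=\frac{P_V-\mu}{1-1/|\nu|}$$
is a probability measure with $P'\le2P_V$. Using (3) again,
$$P'(h\ge b)\le\tfrac12,\qquad \theta_m:=2^{m-b}\,P'(h=m-1)\le\tfrac12\quad(m>b).$$
Put $P''=P'(\,\cdot\mid h<b)$, so that $P''\le4P_V$.

Given $R_\nu=m$ and $I_\nu$, sample $\sigma_V$ from
$$\begin{cases}P_V(\,\cdot\mid\mathcal E_m)&\text{if }I_\nu=V,\\ \theta_m\,P'(\,\cdot\mid h=m-1)+(1-\theta_m)\,P''&\text{if }I_\nu\ne V,\end{cases}$$
omitting any term of weight zero. Averaging the second line over $m$ gives $P'$. So the marginal law of $\sigma_V$ is $\mu+(1-1/|\nu|)P'=P_V$, as required. The coupling has three properties.

1. If $I_\nu=V$, then $\mathcal E_{R_\nu}$ holds. Otherwise $h<R_\nu$.
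2. For every other wall $V'$ adjacent to $\nu$, we have $\mathbb P(I_\nu=V'\mid\sigma_V)\ge1/(2Q_k)$. This holds because $\mu\le P_V/2$, the other walls play symmetric roles, and $|\nu|\le Q_k$.
3. Given any value of $(R_\nu,I_\nu)$ with $I_\nu\ne V$, the law of $\sigma_V$ is at least $P''/2$.

**Gluing.** Choose a root of $\mathcal T$ and sample its variable. Proceed outwards, sampling the children of each vertex conditionally independently from the couplings above.

The resulting law does not depend on the root, since moving the root across an edge only disintegrates the same coupling in the other order. Let $P_W$ be the resulting law of the edge states. It is measurable and equivariant, and satisfies (a). Property 1 gives (b).

**Proof of (c).** Root $\mathcal T$ at the wall $V_0$ containing $e$. By induction, the required event with $A\cap V_0$ in place of $A$ has probability at least $c_{k-1}(M)p_j2^{-m}$. Condition on a value of $\sigma_{V_0}$ in this event.

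At most $M$ nodes $\nu$ adjacent to $V_0$ have an edge of $A$ beyond them. For each such node, avoidability gives an adjacent wall $V_\nu$ whose component of $W\setminus\{\nu\}$ misses $A$. This wall is not $V_0$, since $e\in A$. By property 2, with conditional probability at least $(2Q_k)^{-M}$ we have $I_\nu=V_\nu$ for all these nodes. Condition on this and on their values $R_\nu$.

The branches beyond these nodes are now independent, and at most $M$ of them meet $A$. Consider such a branch. It starts at a wall $V\ne I_\nu$.

If the branch were started from the law $P_V$, each of its edges would have the base law. The probability that it contains an edge of $A$ of rank at least $m$ would then be at most $M2^{1-m}$. If it is started from $P''\le4P_V$, this probability is at most $8M2^{-m}\le1/2$. So by property 3, with conditional probability at least $1/4$, all edges of $A$ in the branch have rank less than $m$.

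Multiplying these bounds gives $c_{k-1}(M)\,p_j\,2^{-m}(2Q_k)^{-M}4^{-M}$, which proves (c). ∎

*Proof of Proposition 7.1.* Fix $k$. Sample the random system, and then sample from $P_W$ independently on all $k$-walls. The result is $G$-invariant.

Let $D$ be a cell of level at most $k$. By (N1), the sets in Lemma 7.2(b), taken over the nodes on $D$, partition the edges of $\partial D$. So every edge of maximal rank on $\partial D$ has label $D$. Hence no edge is maximal on two different cells of level at most $k$.

Now forget everything except the framing and the ranks. Framings form a compact space, and each rank has the same geometric law for every $k$. So these invariant laws form a tight sequence. For any two cells, having no common maximal edge is a clopen condition. Any subsequential weak limit therefore has the required property. ∎

## 8. Proof of Theorem B

Hyperbolicity of the $G_k$ is part of Theorem 2.1.

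Take the framing and ranks from Proposition 7.1. For each cell $D$, choose an edge $e(D)$ of maximal rank on $\partial D$, uniformly and independently. These edges are distinct, and
$$e(D')\in\partial D,\quad D'\ne D\quad\Longrightarrow\quad r(e(D'))<r(e(D)). \tag{8}$$
Let $T$ be obtained from $\Gamma$ by deleting all the edges $e(D)$. Its law is $G$-invariant.

*$T$ is connected.* The ends of $e(D)$ are joined by the rest of $\partial D$. By (8), every deleted edge on this path has smaller rank. By induction on rank, the ends of every deleted edge are joined in $T$.

*$T$ is acyclic.* By Lemma 3.1, a simple cycle in $T$ would be the mod 2 sum of the boundaries of a finite nonempty set of cells. Choose $D$ in this set with $r(e(D))$ maximal. By (8), $e(D)$ lies on no other boundary in the sum. So it belongs to the cycle, although it was deleted.

*The cost.* Each vertex lies in exactly one cell $D$ of level $k$. Let it send mass $1/|\bar E_k|$ to the initial vertex of $e(D)$. By the mass transport principle, the expected number of deleted edges with initial vertex $1$ is $\sum_k1/|\bar E_k|$. Half the expected degree of $T$ is therefore
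$$c=n-\sum_k\frac1{|\bar E_k|}.$$
Since $|\bar E_k|\ge q_k>2^{k+1}$, we have $c>1$. In particular $G$ is infinite.

The product of the law of $T$ with a Bernoulli shift is an essentially free probability measure preserving action of $G$. The tree $T$ defines a treeing of its orbit relation, of cost $c$. By Gaboriau's theorems, a treeing realizes the cost of its relation [Ga1], this cost equals $1+\beta_1^{(2)}(G)$, and $1+\beta_1^{(2)}(G)$ is a lower bound for the cost of every free action [Ga2]. Thus $\operatorname{cost}(G)=1+\beta_1^{(2)}(G)=c$. ∎

## 9. Proof of Theorem A

Take every $q_k$ above the threshold of Theorem B and greater than $2^k/\varepsilon$. Then $G$ and all the $G_k$ are treeable with cost in $(n-\varepsilon,n]$. By Hjorth's theorem they are measure equivalent to $F_2$. It remains to choose the relators.

**Simple torsion groups.** We use the coprime exponent argument of Osin and Thom [OT].

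First, no $G_k$ has a nontrivial finite normal subgroup $N$. Otherwise
$$n-1-\varepsilon<\beta_1^{(2)}(G_k)=\frac{\beta_1^{(2)}(G_k/N)}{|N|}\le\frac{n-1}2,$$
which is false.

We can therefore apply [OT, Proposition 3.4]. It states that if $H$ is a non-elementary hyperbolic group without nontrivial finite normal subgroups, $x\in H$ and $1\ne g\in H$, then the coset $x\langle\!\langle g\rangle\!\rangle$ contains an infinite order element $w$ with $E(w)=\langle w\rangle$.

List the following countably many tasks, beginning with the torsion tasks for the generators, and perform them in order.

- *Torsion task for $g\in G_0$.* If $g$ has infinite order in the current group, take its image as the next $w_k$, with any permitted exponent.
- *Simplicity task for $(x,g)\in S\times G_0$.* If $g\ne1$ in the current group, choose $w_k\in x\langle\!\langle g\rangle\!\rangle$ of infinite order with $E(w_k)=\langle w_k\rangle$. Take $q_k$ to be a large prime not dividing the order of $x$, which is already finite.

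The limit $G$ is an infinite torsion group. Let $1\ne g\in G$. In $G/\langle\!\langle g\rangle\!\rangle$, the order of each generator divides two coprime integers, so this quotient is trivial. Hence $G$ is simple.

Infinitely many steps occur, since no $G_k$ is a torsion group. At each step there are at least two choices of $q_k$, and $w_k$ has order exactly $q_k$ in $G$. So we obtain continuum many distinct kernels in $G_0$. A countable group has only countably many generating $n$-tuples, so there are continuum many isomorphism types.

**A residually finite torsion group.** Perform only the torsion tasks. We use Wise's malnormal special quotient theorem [Wi], [AGM], applied to the almost malnormal quasiconvex subgroup $E_k$. It states that if $G_{k-1}$ is hyperbolic and virtually compact special, then so is $G_k$ whenever $q_k$ is sufficiently divisible. We may therefore make every $G_k$ virtually compact special, and so residually finite.

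After step $k$, choose a finite quotient of $G_k$ that is injective on the ball of radius $k$. Require all later exponents to be divisible by its order. These finite quotients all factor through $G$, and together they separate its elements. So $G$ is a residually finite torsion group. ∎
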